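\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Cut}{\mathscr{C}}
\newcommand{\Mb}{\bar{M}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Frankel and Thomas-Yau Theorems for KM Metrics]{Frankel and Thomas-Yau Theorems for Complete Kim-McCann Metrics}
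\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete Kim-McCann metrics over closed manifolds that satisfy the weak Ma-Trudinger-Wang condition. Complete means that the cost tends to $+\infty$ at the cut locus and that its cost-exponentials are diffeomorphisms defined on entire cotangent spaces. Either both factors are homeomorphic to spheres, or they are real, complex, quaternionic or octonionic projective spaces and the cost is $-\log|\langle x,y\rangle|$ up to normalization. In particular, positive cross-curvature at a single point forces a sphere. This is a para-K\"ahler counterpart of the generalized Frankel conjecture. On all of these spaces we then determine the behavior of the generalized Lagrangian mean curvature flow, without assuming that it avoids the cut locus. The flow exists for all time, and it converges to a special Lagrangian exactly when the densities are stable. Otherwise it approaches the cut locus, and its Lagrangian angle converges to the phase of a canonical Harder-Narasimhan filtration.
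\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kim-McCann \cite{KM} showed that a transport cost $c$ on $M^n\times\Mb^n$ determines a metric of signature $(n,n)$, and that the Ma-Trudinger-Wang (MTW) condition \cite{MTW} is a sign condition on the cross-curvature of this metric. Graphs of optimal maps are then special Lagrangian submanifolds \cite{KMW}. Bhattacharya-Warren-Weser \cite{BWW} recently developed this picture as a para-K\"ahler version of almost Calabi-Yau geometry. They proved that under positive cross-curvature the generalized Lagrangian mean curvature flow converges, \emph{provided} that it remains in a compact set away from the cut locus. They offered this as an analog of the Thomas-Yau conjecture \cite{TY}.

The K\"ahler side of the analogy raises two questions. First, which spaces satisfy the curvature condition? For bisectional curvature this is the Frankel conjecture, proved by Mori \cite{Mori} and Siu-Yau \cite{SY}, and its extension to nonnegative curvature by Mok \cite{Mok}. For cross-curvature the question has a direct analytic meaning, since Loeper \cite{Loeper} showed that the weak MTW condition is necessary for the continuity of optimal maps. Second, what decides whether the flow stays away from the cut locus? In the program of Thomas-Yau and Joyce \cite{Joyce}, convergence should be equivalent to stability, and an unstable flow should produce a Harder-Narasimhan filtration.

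In this paper we answer both questions for \emph{complete} costs. These are the costs that tend to $+\infty$ at the cut locus, and for which the leaves of the two null foliations of the Kim-McCann metric are complete affine spaces. The far-field reflector cost and the cost of Aleksandrov's curvature problem are the classical examples. Throughout, $M$ and $\Mb$ are closed connected manifolds of dimension $n\geq2$. Our main result is the following classification.

\begin{theorem}\label{thm:frankel}
Suppose that $c$ is a complete cost on $M\times\Mb$ satisfying the weak MTW condition. Then one of the following holds.
\begin{enumerate}
\item[(i)] $M$ and $\Mb$ are homeomorphic to $S^n$.
\item[(ii)] There are $\K\in\{\R,\mathbb C,\mathbb H,\mathbb O\}$ and $m\geq2$, with $m=2$ if $\K=\mathbb O$, and diffeomorphisms of $M$ and $\Mb$ onto $\K P^m$, under which
\[
c(x,y)=-\lambda\log|\langle x,y\rangle|+a(x)+\bar a(y)
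\]
for a constant $\lambda>0$ and smooth functions $a,\bar a$.
\end{enumerate}
Conversely, every cost in \textup{(ii)} is complete and satisfies the weak MTW condition. If the strong MTW condition holds at one point, then \textup{(i)} holds.
\end{theorem}

Complete costs are introduced in Definition \ref{def:complete}, the MTW conditions in Definition \ref{def:mtw}, and the costs in (ii) in Example \ref{ex:proj}. No symmetry is assumed. As in Mok's theorem, one model is flexible and the others are rigid: the sphere carries infinite-dimensional families of such costs (Example \ref{ex:sphere}), while each projective space carries essentially one.

Our next result is a Thomas-Yau theorem on all of these spaces. Let $\Cut$ be the cut locus, and let $\rho,\rb$ be smooth positive probability densities on $M,\Mb$. We call $(\rho,\rb)$ \emph{stable} if
\begin{equation}\label{eq:stable}
\rho(A)+\rb(B)<1\quad\text{for all nonempty closed $A,B$ with $A\times B\subset\Cut$,}
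\end{equation}
and \emph{semistable} if the weak inequality holds.

\begin{theorem}\label{thm:TY}
Suppose that $c$ is a complete cost satisfying the weak MTW condition, and that $L_0$ is a spacelike Lagrangian graph over $M$. Then the generalized Lagrangian mean curvature flow $L_t$ starting from $L_0$ exists for all time, and the following are equivalent.
\begin{enumerate}
\item[(a)] The pair $(\rho,\rb)$ is stable.
\item[(b)] There is a spacelike special Lagrangian graph over $M$.
\item[(c)] $L_t$ remains in a compact set disjoint from $\Cut$.
\item[(d)] $L_t$ converges smoothly and exponentially to the graph of the optimal map.
\end{enumerate}
If these conditions fail, then $\max_{L_t}c\to\infty$ as $t\to\infty$.
\end{theorem}

The flow and the Lagrangian angle are recalled in Section \ref{ss:flow}. On the projective spaces every pair of densities is stable, so the flow always converges. On the sphere, unstable pairs occur even under the strong MTW condition. Thus the hypothesis of \cite{BWW} on the cut locus cannot be dropped, and for complete costs it is precisely stability.

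The last result describes the flow whether or not it converges. For $A\subset M$, let $A^\perp$ be the set of $y\in\Mb$ with $A\times\{y\}\subset\Cut$.

\begin{theorem}\label{thm:HN}
In the setting of Theorem \ref{thm:TY}, regard the Lagrangian angle $\theta_t$ of $L_t$ as a function on $M$. There is $\theta_\infty\in L^\infty(M)$, independent of $L_0$, with the following properties.
\begin{enumerate}
\item[(i)] $\theta_t\to\theta_\infty$ in $L^p$ for every $p<\infty$. The volume of $L_t$ increases to the supremum of the volumes of all spacelike Lagrangian graphs.
\item[(ii)] There is a decreasing family of totally convex sets $Z_\alpha\subset M$, $\alpha\in\R$, with $Z_\alpha=\{\theta_\infty\geq\alpha\}$ up to null sets. Up to null sets, $Z_\alpha$ is the largest closed set $A$ that maximizes $e^{-2\alpha}\rho(A)+\rb(A^\perp)$. Moreover,
\[
\rb(\Mb\setminus Z_\alpha^\perp)=\int_{Z_\alpha}e^{-2\theta_\infty}\rho .
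\]
\item[(iii)] $\theta_\infty=0$ if and only if $(\rho,\rb)$ is semistable.
\end{enumerate}
\end{theorem}

Totally convex sets are introduced in Definition \ref{def:tc}. The $Z_\alpha$ play the role of the maximal destabilizing subobjects of phase at least $\alpha$.

\begin{remark}
Completeness is essential to our method. The results do not cover the Riemannian cost $d^2/2$, whose gradient is bounded at the cut locus; see \cite{OAI} for recent progress on that cost. Nor do they cover locally defined costs such as that of the flat torus. The blow-up of the cost cannot be omitted from Theorem \ref{thm:frankel} (Example \ref{ex:torus}). We do not know whether an exotic sphere can occur in case (i).
\end{remark}

The proof of Theorem \ref{thm:frankel} starts from the fact that each point of $M$ gives an affine chart on $\Mb$. By Loeper's maximum principle, the complement of one chart is convex in all the others. We show that such a set is contractible if it has a boundary, which gives the sphere. The use of totally convex sets is modeled on Cheeger-Gromoll \cite{CG}. In the remaining case these complements behave like the hyperplanes of a projective geometry. We borrow the notion of a spread from the theory of translation planes \cite{Salz}, show that an exponential of the cost is a polynomial, and read off a normed division algebra from its coefficients.

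\subsection{Relation to Reflectors, Gauss Curvature Flows and the Sinkhorn Algorithm}

The reflector problem and Aleksandrov's problem were written as transport problems in \cite{Wang} and \cite{Oliker}. Many further MTW costs on space forms are known \cite{MTW,TW,LL,Ng}. The complex and quaternionic costs in Theorem \ref{thm:frankel} are quotients of the Aleksandrov cost, in the spirit of \cite{KM2}. We know of no earlier theorem that determines the manifold or the cost from the MTW condition and completeness.

Kim-Streets-Warren \cite{KSW} proved convergence of the flow under the strong MTW condition and a stay-away hypothesis, which the reflector cost satisfies. For the Aleksandrov cost, \eqref{eq:stable} is Aleksandrov's condition, and related Gauss curvature flows are shown to converge in \cite{LSW,CWX}. For general infinite-valued costs, Artstein-Avidan-Sadovsky-Wyczesany \cite{ASW} obtain Kantorovich potentials from a strict inequality of this kind. Our second derivative estimate is an adaptation of Trudinger-Wang \cite{TW} and Kitagawa \cite{Kit}, with the barrier of Jiang-Trudinger-Yang \cite{JTY}.

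Theorem \ref{thm:HN} has a discrete precedent. When a matrix cannot be scaled, the marginals of the Sinkhorn algorithm converge to an entropy minimizer that is described by a principal partition; see Baradat-Ventre \cite{BV} and Hayashi-Hirai-Sakabe \cite{HHS}. Their description is the model for ours.

\subsection{Organization}

Section 2 contains the definitions and examples. In Section 3 we study totally convex sets and obtain the sphere alternative. In Section 4 we prove rigidity and complete the proof of Theorem \ref{thm:frankel}. Long-time existence is proved in Section 5, and Theorems \ref{thm:TY} and \ref{thm:HN} in Section 6.

\section{Geometric Background}

\subsection{Complete Costs}

We use $x,x'$ for points of $M$ and $y,z$ for points of $\Mb$. Given $c:M\times\Mb\to(-\infty,\infty]$, let $N=\{c<\infty\}$, and call $\Cut=\{c=\infty\}$ the \emph{cut locus}. Their slices are denoted by $N_x,\Cut_x\subset\Mb$ and $N^y,\Cut^y\subset M$.

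\begin{definition}\label{def:complete}
The cost $c$ is \emph{complete} if the following hold.
\begin{enumerate}
\item[(C1)] $c$ is continuous on $M\times\Mb$ and smooth on $N$.
\item[(C2)] For all $x$ and $y$, the following maps are diffeomorphisms:
\[
P_x=-d_xc(x,\cdot):N_x\to T_x^*M,\qquad Q_y=-d_yc(\cdot,y):N^y\to T_y^*\Mb .
\]
\end{enumerate}
\end{definition}

The Kim-McCann metric is $h=-c_{i\bar s}\,dx^i\,dy^s$ on $N$. The slices $N_x$ and $N^y$ are totally geodesic, and their geodesics are the straight lines in the coordinates $P_x$ and $Q_y$ \cite{KM}. So (C2) says that $h$ is nondegenerate and that the slices are connected, simply connected and geodesically complete. It holds, for instance, if $h$ is nondegenerate, the slices are nonempty and connected, and $|d_xc|,|d_yc|\to\infty$ at $\Cut$, because a proper local diffeomorphism from a connected manifold to $\R^n$ is a diffeomorphism.

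From now on $c$ is complete. Then $N\cong T^*M\cong T^*\Mb$, so the projections of $N$ to $M$ and $\Mb$ are homotopy equivalences. The hypotheses are symmetric in the two factors, and we use each statement below together with its mirror image.

We regard $N_x$ and $N^y$ as affine spaces, and call them \emph{charts}. For $z,y\in N_x$, let $v_x(z,y)\in T_z\Mb$ be the initial velocity of the segment from $z$ to $y$ in the chart $N_x$. Define the continuous functions
\begin{align*}
F_{x,x'}&=c(x,\cdot)-c(x',\cdot):N_x\to[-\infty,\infty),\\
F^{z,y}&=c(\cdot,z)-c(\cdot,y):N^z\to[-\infty,\infty).
\end{align*}
Where they are finite,
\begin{equation}\label{eq:grad}
dF_{x,x'}(z)=Q_z(x')-Q_z(x),\qquad dF^{z,y}(x)=v_x(z,y).
\end{equation}
In the second formula, directions in $N^z$ are identified with covectors $\nu\in T_z^*\Mb$. To check it, let $x(t)$ be the line through $x$ in direction $\nu$, so that $-c_{xy}(\dot x,\cdot)=\nu$. The derivative of $F^{z,y}$ along it is $\langle P_x(y)-P_x(z),\dot x\rangle=-c_{xy}(\dot x,v_x(z,y))$. By \eqref{eq:grad}, these functions have no critical points when $x\neq x'$ and $z\neq y$.

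\subsection{Cross-curvature}

Let $(x,y)\in N$, and let $x(s)$ and $y(t)$ be the lines in $N^y$ and $N_x$ with initial velocities $\xi\in T_xM$ and $\bar\xi\in T_y\Mb$. Up to a positive factor, the cross-curvature of $h$ is
\[
\mathfrak S(\xi,\bar\xi)=-\partial_s^2\partial_t^2\,c(x(s),y(t))\big|_{s=t=0}.
\]
Since $d_yc(x(s),y)$ is affine in $s$, one may replace $y(t)$ by any curve with the same initial velocity.

\begin{definition}\label{def:mtw}
The \emph{weak MTW condition} holds if $\mathfrak S(\xi,\bar\xi)\geq0$ whenever $c_{xy}(\xi,\bar\xi)=0$. The \emph{strong MTW condition} holds at a point if the inequality is strict there for all such nonzero $\xi,\bar\xi$.
\end{definition}

The strong condition is the positive cross-curvature condition of \cite{BWW}. As $\mathfrak S$ is quadratic in $\xi$, the weak condition implies that on compact subsets of $N$,
\begin{equation}\label{eq:mtw}
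\mathfrak S(\xi,\bar\xi)\geq-C|\xi|\,|\bar\xi|\,|c_{xy}(\xi,\bar\xi)|.
\end{equation}
The next lemma is Loeper's maximum principle \cite{Loeper}. We include the argument of \cite{KM} because our costs take the value $+\infty$.

\begin{lemma}\label{lem:loeper}
Assume the weak MTW condition. Let $y(t)$ be a line in $N_x$, and let $f(t)=F_{x,x'}(y(t))$. If $f(t_0)$ is finite and $f'(t_0)\geq0$, then $f$ is nondecreasing on $[t_0,\infty)$. Consequently, the sets $\{F_{x,x'}\leq a\}$ and $\Cut_{x'}\cap N_x$ are closed and convex in $N_x$.
\end{lemma}

\begin{proof}
Fix $t$ with $f(t)$ finite, and let $x(s)$, $0\leq s\leq1$, be the segment from $x$ to $x'$ in $N^{y(t)}$. Put
\[
\gamma(s)=\partial_\tau^2\big[c(x,y(\tau))-c(x(s),y(\tau))\big]\big|_{\tau=t}.
\]
Then $\gamma(0)=0$ and $\gamma(1)=f''(t)$. Also $\gamma'(0)=0$, since $P_x(y(\tau))$ is affine in $\tau$. Moreover $\gamma''=\mathfrak S(\dot x,\dot y)$, and $-c_{xy}(\dot x,\dot y)=f'(t)$ by \eqref{eq:grad}. Hence \eqref{eq:mtw} gives $f''\geq-C|f'|$ locally on $\{f>-\infty\}$.

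It follows that if $f'>0$ at some point, then $f$ is finite with $f'>0$ at all later points. Likewise, if $f'<0$ at some point, then $f'<0$ at all earlier points. This proves the first assertion. Applied to both orientations of the line, it shows that $f$ is at most the larger of its endpoint values on any interval.
\end{proof}

We will often use that a closed convex set containing a line is invariant under translation along that line.

\subsection{Examples}

For a Riemannian metric $g$ on $M$, put
\begin{equation}\label{eq:A}
\sA(x,p)=-\nabla_x^2c\,(x,P_x^{-1}(p)).
\end{equation}
Then $\mathfrak S(\xi,\bar\xi)$ is the second derivative of $p\mapsto\sA(x,p)(\xi,\xi)$ in the direction $\eta=dP_x(\bar\xi)$, and $-c_{xy}(\xi,\bar\xi)=\eta(\xi)$.

\begin{example}\label{ex:sphere}
For $0\leq a\leq1$, let $c_a=-\log(a+x\cdot y)_+$ on $S^n\times S^n$. The Aleksandrov cost is $c_0$, and $c_1$ is the reflector cost up to $y\mapsto-y$. With $s=(a+x\cdot y)^{-1}$ we have $p=s(y-(x\cdot y)x)$, which shows that $c_a$ is complete. Further,
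\[
\sA=(as-1)g-p\otimes p,\qquad|p|^2=(1-a^2)s^2+2as-1 .
\]
The second equation shows that $s$ has positive definite Hessian in $p$. So the weak MTW condition holds, and the strong one holds everywhere if $a>0$. In that case every $C^4$-small perturbation supported in a fixed compact subset of $N$ is again an example. If $a<1$, densities concentrated near a pair of antipodal points are not semistable.
\end{example}

\begin{example}\label{ex:proj}
Realize $\K P^m$ as the set of Hermitian idempotent matrices of trace one and size $m+1$ over $\K$, with $m\leq2$ if $\K=\mathbb O$; see \cite{Baez}. Let $\circ$ be the Jordan product. Define $|\langle x,y\rangle|^2=\tr(x\circ y)\geq0$ and $c_\K=-\log|\langle x,y\rangle|$. This cost is symmetric and invariant under a transitive group, so it suffices to work at $e=\operatorname{diag}(1,0,\dots,0)$.

The set $N_e$ consists of the matrices $y_w=(1+|w|^2)^{-1}(1,w)(1,w)^*$ with $w\in\K^m$. Tangent vectors at $e$ are given by off-diagonal blocks $\xi\in\K^m$, and $P_e(y_w)(\xi)=\operatorname{Re}(\xi^*w)$. Hence $c_\K$ is complete. The function
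\[
e^{2F_{e,x'}(y_w)}=\tr\big(x'\circ(1,w)(1,w)^*\big)
\]
is a nonnegative quadratic polynomial in $w$, and so is convex. Thus, in the notation of the proof of Lemma \ref{lem:loeper}, $f'(t)=0$ implies $f''(t)\geq0$. Applying this with $x(s)$ in place of $x'$ gives $\gamma(s)\geq0$, and so $\gamma''(0)\geq0$. This is the weak MTW condition. The set $\Cut_e$ is a copy of $\K P^{m-1}$.
\end{example}

\begin{example}\label{ex:torus}
On a flat torus of injectivity radius greater than $1$, consider the cost $\sqrt{1-d^2}$ from \cite{MTW} on $N=\{d<1\}$. It satisfies (C2), and $\sA=\sqrt{1+|p|^2}\,(g+p\otimes p)$, so it satisfies the strong MTW condition. It does not tend to $+\infty$ at the boundary of $N$.
\end{example}

\subsection{The Lagrangian Angle and the Flow}\label{ss:flow}

For $u\in C^\infty(M)$, let $T_u(x)=P_x^{-1}(du(x))$, and let $L_u\subset N$ be the graph of $T_u$. It is Lagrangian, and its induced metric is
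\[
w=\nabla^2u-\sA(x,\nabla u)=-c_{xy}\,DT_u .
\]
We call $u$ \emph{admissible} if $w>0$, that is, if $L_u$ is spacelike. For example, $u=0$ is admissible in Examples \ref{ex:sphere} and \ref{ex:proj}. Under the weak MTW condition $H^1(M;\R)=0$ by Theorem \ref{thm:frankel}, so every spacelike Lagrangian graph is of this form.

Put $\sigma_u=T_u^*\rb$. By \cite[Section 2]{BWW}, the Lagrangian angle of $L_u$, and its volume in the Kim-McCann-Warren metric, are
\[
\theta=\tfrac12\log(\rho/\sigma_u),\qquad\operatorname{Vol}(L_u)=\int_Me^{-\theta}\rho .
\]
We call $L_u$ \emph{special} if $\theta$ is constant. Up to tangential reparametrization, the generalized Lagrangian mean curvature flow is the equation $u_t=-2\theta$ \cite[Section 5.1]{BWW}. That is,
\begin{equation}\label{eq:flow}
u_t=\log(\sigma_u/\rho)=\log\det w-\Psi(x,\nabla u),
\end{equation}
where $\Psi$ is a smooth function on $T^*M$. We work only with this equation.

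\section{Totally Convex Sets and the Sphere Alternative}

For the rest of the paper we assume the weak MTW condition.

\begin{definition}\label{def:tc}
A closed subset of $\Mb$ or $M$ is \emph{totally convex} if it meets every chart in a convex set. It is \emph{flat} if it meets every chart in an affine subspace. Empty intersections are allowed.
\end{definition}

Both classes are closed under intersections. By Lemma \ref{lem:loeper}, each $\Cut_x$ is totally convex. A nonempty connected totally convex set $Z$ is a compact topological manifold with boundary. In each chart, $\partial Z$ and $Z^\circ=Z\setminus\partial Z$ are the relative boundary and the relative interior of a convex set. If $\partial Z=\emptyset$, then $Z$ is a flat smooth submanifold.

Two points need not lie in a common chart, as antipodal points for the cost $c_0$ show. We first prove that this is rare.

\begin{lemma}\label{lem:finite}
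For each $z\in\Mb$, the set $D(z)=\{y:N^y\cap N^z=\emptyset\}$ is finite.
\end{lemma}

\begin{proof}
The set $D(z)=\bigcap_{x\in N^z}\Cut_x$ is closed and does not contain $z$. Let $y_1$ be a point of its topological boundary in $\Mb$, and choose $x\in N^{y_1}$. Suppose that $N_x$ contains a second point $y_2$ of $D(z)$.

Take any $y$ in the nonempty open set $N_x\setminus D(z)$. The chart $N^y$ meets each of $N^z$, $N^{y_1}$ and $N^{y_2}$. So for $i=1,2$, the sets $\Cut^z\cap N^y$ and $\Cut^{y_i}\cap N^y$ are proper closed convex subsets that together cover $N^y$. Each lies in a half-space, and hence the other contains a half-space. Therefore both are half-spaces, with parallel boundaries.

The sublevel set of $F^{y,y_i}$ through $x$ is a proper convex set containing $\Cut^{y_i}\cap N^y$. So it too is a half-space with boundary parallel to that of $\Cut^z\cap N^y$. By \eqref{eq:grad}, $v_x(y,y_1)$ and $v_x(y,y_2)$ are parallel. Thus every $y$ in an open subset of $N_x$ is collinear with $y_1$ and $y_2$, which is impossible as $n\geq2$.

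Hence every boundary point of $D(z)$ is isolated in $D(z)$. If $D(z)$ had interior points, a boundary point of its interior would contradict this. So the compact set $D(z)$ is discrete.
\end{proof}

\begin{proposition}\label{prop:contractible}
A connected totally convex set $Z\subset\Mb$ with $\partial Z\neq\emptyset$ is contractible.
\end{proposition}

\begin{proof}
Fix $z\in\partial Z$. The tangent cone of $Z$ at $z$ does not depend on a chart. It is a convex cone that is not a linear subspace, so some $\nu\in T_z^*\Mb$ is nonpositive on it and not identically zero on it. For every $x\in N^z$ we then have
\begin{equation}\label{eq:support}
\langle\nu,v_x(z,y)\rangle<0\quad\text{for all }y\in Z^\circ\cap N_x .
\end{equation}
Let $x(t)$ be a line in $N^z$ in direction $\nu$, and let $y\in Z^\circ$. If $y\in N_{x(t_0)}$, then $F^{z,y}(x(t))$ has negative derivative at $t_0$, by \eqref{eq:grad} and \eqref{eq:support}. By Lemma \ref{lem:loeper} it is finite for all $t\leq t_0$. So the sets $Z^\circ\cap N_{x(t)}$ increase as $t\to-\infty$.

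We claim that their union is $Z^\circ\setminus D(z)$. Suppose that $y\in Z^\circ$ lies in none of them. Then the whole line $x(t)$ lies in $\Cut^y$, so every sublevel set of $F^{z,y}$ is invariant under translation by $\nu$. If there were a point $x\in N^y\cap N^z$, the derivative of $F^{z,y}$ at $x$ in direction $\nu$ would vanish, contrary to \eqref{eq:support}. Thus $y\in D(z)$, and the claim follows.

So $Z^\circ\setminus D(z)$ is an increasing union of relatively open sets, each convex in some chart. It is nonempty by Lemma \ref{lem:finite}, and hence contractible. Let $k=\dim Z\geq1$. Since $Z^\circ$ is a connected noncompact $k$-manifold, we have an exact sequence with $\mathbb Z_2$ coefficients
\[
0=H_k(Z^\circ)\to H_k(Z^\circ,Z^\circ\setminus D(z))\to\tilde H_{k-1}(Z^\circ\setminus D(z))=0 .
\]
The middle group has one generator for each point of the finite set $Z^\circ\cap D(z)$. So this set is empty and $Z^\circ$ is contractible. Finally, $Z$ is homotopy equivalent to $Z^\circ$.
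\end{proof}

\begin{corollary}\label{cor:dichotomy}
Either $M$ and $\Mb$ are homeomorphic to $S^n$, or there is an integer $k$ with $1\leq k<n$ such that every $\Cut_x$ and every $\Cut^y$ is a connected flat submanifold of dimension $k$.
\end{corollary}

\begin{proof}
The set $\Cut_x$ is the decreasing intersection of the complements in $\Mb$ of open round balls of $N_x$. These are compact and connected, so $\Cut_x$ is nonempty and connected. Also $\Mb/\Cut_x\cong S^n$. As $\Cut_x$ is a compact manifold with boundary, it is an absolute neighborhood retract, and its inclusion is a cofibration.

If some $\Cut_x$ or $\Cut^y$ is contractible, it follows that $M\simeq\Mb\simeq S^n$. The Poincar\'e conjecture, proved by Smale, Freedman and Perelman, then gives the first alternative.

Otherwise, by Proposition \ref{prop:contractible}, each $\Cut_x$ is a closed flat submanifold of dimension between $1$ and $n-1$. The exact sequence of the pair $(\Mb,\Cut_x)$ gives $H^j(\Cut_x;\mathbb Z_2)\cong H^j(\Mb;\mathbb Z_2)$ for $j<n$. So $\dim\Cut_x$ is the largest $j<n$ with $H^j(\Mb;\mathbb Z_2)\neq0$. Since $M\simeq\Mb$, each $\Cut^y$ has the same dimension.
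\end{proof}

\section{Rigidity of the Projective Spaces}

In this section we assume the second alternative of Corollary \ref{cor:dichotomy}, and we put $d=n-k$. Every chart is now dense, so any two points of $\Mb$ lie in a common chart.

\subsection{Hyperplanes and Lines}

\begin{lemma}\label{lem:hyper}
If $y\neq z$, then $\Cut^y\cap N^z$ is a $k$-plane in $N^z$, and it is dense in $\Cut^y$. Moreover, $\Cut^y\cap\Cut^z\neq\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $\Cut^y\cap\Cut^z$ has nonempty interior in $\Cut^y$. By flatness this interior is also closed, so $\Cut^y\subset\Cut^z$. An inclusion between closed connected $k$-manifolds is an equality. Hence $y$ and $z$ both belong to
\[
\{y':\Cut^{y'}=\Cut^z\}=\bigcap_{x\in\Cut^z}\Cut_x .
\]
This set is compact and flat, and it lies in $N_x$ for any $x\in N^z$. So it is a single point, a contradiction. This proves the first assertion. The second follows because a $k$-plane is not compact.
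\end{proof}

Let $V(z,y)\subset T_z^*\Mb$ be the direction of the $k$-plane $\Cut^y\cap N^z$. Let $E(z,y)\subset T_z\Mb$ be its annihilator, which has dimension $d$.

\begin{lemma}\label{lem:proper}
The function $F^{z,y}$ is invariant under $V(z,y)$, and its sublevel sets are compact modulo $V(z,y)$. The vectors $v_x(z,y)$, $x\in N^z\cap N^y$, lie in $E(z,y)$, and every nonzero vector of $E(z,y)$ is a positive multiple of one of them.
\end{lemma}

\begin{proof}
Each sublevel set is convex and contains $\Cut^y\cap N^z$, which gives the invariance. In the $d$-dimensional quotient, the sublevel sets decrease to a point. So they are compact convex bodies at all sufficiently negative levels $a$, and then $\Sigma_a=\{F^{z,y}=a\}$ is homotopy equivalent to $S^{d-1}$.

Now $\Sigma_a$ is also the boundary of $\{F^{y,z}\leq-a\}$ in the chart $N^y$. That set is the product of $V(y,z)$ with a closed convex set $B\subset\R^d$ having interior points. If $B$ were unbounded, radial projection would identify $\partial B$ with a proper open subset of $S^{d-1}$, so that $\tilde H_{d-1}(\Sigma_a)=0$. Hence $B$ is compact. So the sublevel sets of $F^{y,z}$ are compact modulo $V(y,z)$ at arbitrarily large levels, and we may exchange $y$ and $z$.

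The last assertion follows from \eqref{eq:grad}, since a compact convex body has outer normals in all directions.
\end{proof}

A \emph{spread} of a vector space is a family of $d$-dimensional subspaces such that each nonzero vector lies in exactly one of them.

\begin{lemma}\label{lem:spread}
For each $z$, the spaces $E(z,y)$, $y\neq z$, form a spread $\cE_z$ of $T_z\Mb$. In any chart containing $z$ and $y$, the $d$-planes $z+E(z,y)$ and $y+E(y,z)$ coincide.
\end{lemma}

\begin{proof}
Let $y'\neq z$ lie on the segment from $z$ to $y$ in a chart $N_x$. We first show that $E(z,y')=E(z,y)$. Let $x(t)$ be a line through $x$ in $N^z$ with direction $\nu\in V(z,y)$. Then $F^{z,y}(x(t))$ is constant, which means that
\[
F_{x,x(t)}(z)=F_{x,x(t)}(y).
\]
Also $dF_{x,x(t)}(z)=t\nu$ annihilates $v_x(z,y)$. By Lemma \ref{lem:loeper}, $F_{x,x(t)}$ is nondecreasing along the segment, and hence constant on it. So $F^{z,y'}(x(t))$ is constant in $t$, and $\nu\in V(z,y')$ by Lemma \ref{lem:proper}. The two spaces have the same dimension, so they are equal.

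Fix a chart containing $z$, and in it define $\hat E(\xi)=E(z,z+\xi)$ for $\xi\neq0$. We have shown that $\hat E$ is constant on rays. It is continuous, because $E(z,y)$ is spanned by the vectors $v_x(z,y)$, which depend continuously on $y$. For any $y\neq z$ and $x\in N^z\cap N^y$, the space $E(z,\cdot)$ is constant along the segment from $z$ to $y$ in $N_x$. This curve is tangent to $v_x(z,y)$ at $z$, so $\hat E(v_x(z,y))=E(z,y)$ by continuity. By Lemma \ref{lem:proper}, $\hat E(\xi)=E(z,y)$ for every nonzero $\xi\in E(z,y)$. Since also $\xi\in\hat E(\xi)$ for all $\xi\neq0$, we have a spread.

For $E\in\cE_z$, let $\ell=\{z\}\cup\{y\neq z:E(z,y)=E\}$. As $v_x(z,y)\in E(z,y)$, we get $\ell\cap N_x=z+E$ for every $x\in N^z$. Let $y\in\ell\setminus\{z\}$. For all $x\in N^z\cap N^y$, the vector $v_x(y,z)$ is then tangent to $\ell$. So $E(y,z)=T_y\ell$, which is the last assertion.
\end{proof}

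\subsection{Polynomial Form of the Cost}

Fix $(x_0,y_0)\in N$. Let $W$ be the chart $N_{x_0}$ with origin $y_0$, identified with $T_{y_0}\Mb$, and write $\cE=\cE_{y_0}$. For $x\in\Cut^{y_0}$, put
\[
\varphi_x=F_{x_0,x},\qquad V_x=\Cut_x\cap W .
\]
Thus $V_x$ is a linear subspace of codimension $d$, and $\varphi_x$ is invariant under $V_x$. By Lemma \ref{lem:hyper}, each nonzero $y\in W$ lies outside some $V_x$.

\begin{lemma}\label{lem:persp}
\begin{enumerate}
\item[(a)] Let $E\in\cE$. Each $V_x$ either contains $E$ or is complementary to $E$. For nonzero $y,y'\in E$, the difference $\varphi_x(y')-\varphi_x(y)$ is the same for all $x$ with $V_x$ complementary to $E$.
\item[(b)] For distinct $E_1,E_2\in\cE$, some $V_x$ contains $E_2$ and is complementary to $E_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume $y\neq y'$. By Lemma \ref{lem:spread}, $y'\in E=y+E(y,y_0)$, and so $V(y,y')=V(y,y_0)$. Hence $F^{y,y'}$ is constant on the plane $\Cut^{y_0}\cap N^y$. The constant is finite, since otherwise $\Cut^{y'}$ would contain this plane, contrary to Lemma \ref{lem:hyper}. Thus $y\notin V_x$ implies $y'\notin V_x$. Finally, $\varphi_x(y')-\varphi_x(y)=F^{y,y'}(x)-F^{y,y'}(x_0)$.

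(b) Take nonzero $y_i\in E_i$. As $y_2\notin E_1=y_1+E(y_1,y_0)$, the spaces $E(y_1,y_2)$ and $E(y_1,y_0)$ are distinct members of a spread. So their annihilators span $T_{y_1}^*\Mb$, and the planes $\Cut^{y_2}\cap N^{y_1}$ and $\Cut^{y_0}\cap N^{y_1}$ have a common point $x$. Then $y_2\in V_x$ and $y_1\notin V_x$, and we apply (a).
\end{proof}

\begin{lemma}\label{lem:euclid}
There is $\lambda>0$ such that, for every $x\in\Cut^{y_0}$, the function $e^{\varphi_x/\lambda}$ is a Euclidean norm on $W/V_x$. The restrictions of these functions to a given $E\in\cE$ are multiples of one Euclidean norm $|\cdot|_E$.
\end{lemma}

\begin{proof}
For real $t\neq0$, define $\chi_t(y)=\varphi_x(ty)-\varphi_x(y)$, using any $x$ with $y\notin V_x$. By Lemma \ref{lem:persp}(a), this is a well-defined smooth function on $W\setminus\{0\}$. Let $y\in E_1\in\cE$, and let $\xi\notin E_1$. By Lemma \ref{lem:persp}(b) we may choose $x$ with $\xi\in V_x$ and $y\notin V_x$. Hence $d\chi_t(y)\xi=0$. Such $\xi$ are dense because $d<n$, so $\chi_t$ is constant.

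This constant is continuous in $t$ and satisfies $\chi_{ts}=\chi_t+\chi_s$. So $\chi_t=\lambda\log|t|$, and $\lambda>0$ since $\varphi_x(0)=-\infty$. Thus $e^{\varphi_x/\lambda}$ is absolutely homogeneous and has convex sublevel sets, so it is a norm on $W/V_x$. By Lemma \ref{lem:persp}(a), the restrictions to $E$ are multiples of one norm $|\cdot|_E$. In other words, whenever $E$ is complementary to $V_x$, the projection $E\to W/V_x$ is a linear similarity.

It remains to show that $|\cdot|_E$ is Euclidean. Let $E_1\neq E_2$ be in $\cE$, and let $y_i\in E_i$ be nonzero. Choose $V_{x_1}\supset E_2$ complementary to $E_1$, and $V_{x_2}\supset E_1$ complementary to $E_2$. The member $E_3\in\cE$ containing $y_1+y_2$ is complementary to both. The projections
\[
E_1\longrightarrow W/V_{x_1}\longleftarrow E_3\longrightarrow W/V_{x_2}\longleftarrow E_2
\]
therefore combine to a linear similarity $E_1\to E_2$ that takes $y_1$ to $y_2$. Since $y_1$ is arbitrary, the linear isometry group of $|\cdot|_{E_1}$ is transitive on its unit sphere. This compact group preserves an inner product, so the norm is Euclidean.
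\end{proof}

Identify the chart $N^{y_0}$, with origin $x_0$, with $W^*=T_{y_0}^*\Mb$. We write $q=Q_{y_0}(x)-Q_{y_0}(x_0)$ for its points, and $p=v_{x_0}(y_0,y)$ for those of $W$. The cross-difference
\begin{equation}\label{eq:G}
G(q,p)=F_{x_0,x}(y)-F_{x_0,x}(y_0)=F^{y_0,y}(x)-F^{y_0,y}(x_0)
\end{equation}
vanishes if $q=0$ or $p=0$. By \eqref{eq:grad}, $\partial_pG(q,0)=q$ and $\partial_qG(0,p)=p$.

\begin{proposition}\label{prop:poly}
After multiplying $c$ by a positive constant, $e^{2F_{x_0,x}}$ is a polynomial of degree at most two on $W$ for every $x\in M$, and the mirror statement holds. Moreover,
\begin{equation}\label{eq:b}
b(q,p):=e^{2G(q,p)}=1+2\langle q,p\rangle+R(q,p),
\end{equation}
where $R$ is a polynomial that is homogeneous of degree two in each of $q$ and $p$.
\end{proposition}

\begin{proof}
The constant of Lemma \ref{lem:euclid} might depend on $(x_0,y_0)$. Any two points of $N_{x_0}$ lie in a common $\Cut_x$ by Lemma \ref{lem:hyper}, and $F_{x_0,x}$ has the same degree of homogeneity about each of them. So $\lambda=\lambda(x_0)$. For $x\neq x_0$ we can place the origin on $\Cut_x$. Hence $e^{F_{x_0,x}/\lambda}$ is the distance to the plane $\Cut_x\cap N_{x_0}$, measured by a Euclidean norm on the quotient. The mirror argument gives a constant $\bar\lambda(y_0)$.

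Choose $(q,p)$ with $G(q,p)=-\infty$. Homogeneity about $p$ gives $G(q,sp)=\lambda\log|1-s|$, and differentiating at $s=0$ gives $\langle q,p\rangle=-\lambda$. In the same way $\langle q,p\rangle=-\bar\lambda$. So $\lambda(x_0)=\bar\lambda(y_0)$ for all $(x_0,y_0)$ in the connected open set $N$. Both are therefore equal to one constant, which we scale to $1$.

Now $b$ is a polynomial of degree at most two in each variable separately, and hence a polynomial. The values and first derivatives of $G$ on $\{q=0\}$ and $\{p=0\}$ give \eqref{eq:b}.
\end{proof}

\subsection{The Division Algebra}

\begin{proposition}\label{prop:normal}
There are $\K\in\{\R,\mathbb C,\mathbb H,\mathbb O\}$ of dimension $d$ and $m\geq2$, with $m=2$ if $\K=\mathbb O$, and dual identifications of $W$ and $W^*$ with Euclidean $\K^m$, such that for $q_1\neq0$,
\begin{equation}\label{eq:normal}
R(q,p)=|q_1|^2\Big|p_1+\sum_{i\geq2}\overline{(q_iq_1^{-1})}\,p_i\Big|^2 .
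\end{equation}
In particular, $n$ and $d$ determine $b$ up to a linear change of coordinates.
\end{proposition}

\begin{proof}
Let $\cE^*$ be the spread at $x_0$, viewed in $W^*$. Denote by $E(p)\in\cE$ and $E^*(q)\in\cE^*$ the members containing given nonzero vectors. Write $R(q,p)=\langle S(q)p,p\rangle$ with $S(q):W\to W^*$ symmetric.

\emph{Step 1: properties of $R$.} For $q\neq0$, the function $b(q,\cdot)$ is a squared distance to a plane with direction $E^*(q)^\perp$. So $S(q)$ is positive semidefinite with image $E^*(q)$. Since the minimum of $b(q,\cdot)$ is $0$,
\begin{equation}\label{eq:min}
\langle q,p\rangle=1\quad\text{whenever }S(q)p=q .
\end{equation}
The kernel of $R(\cdot,p)$ is likewise $E(p)^\perp$. Thus, for nonzero $q$ and $p$,
\begin{equation}\label{eq:kernel}
R(q,p)=0\iff q\perp E(p)\iff p\perp E^*(q).
\end{equation}

Next, as $t\to\infty$, the points $x(t)=tq$ of $N^{y_0}$ subconverge to some $x\in\Cut^{y_0}$. The polynomial $t^{-2}b(tq,\cdot)$ is a multiple of $e^{2F_{x_0,x(t)}}$, and it tends to $R(q,\cdot)$. So $R(q,\cdot)$ is a multiple of $e^{2\varphi_x}$. By Lemma \ref{lem:euclid}, its restriction to any $E\in\cE$ is a multiple of $|\cdot|_E^2$.

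\emph{Step 2: block decomposition.} By \eqref{eq:kernel}, a member of $\cE$ and a member of $\cE^*$ are either orthogonal or perfectly paired. Also, the annihilator of a member of one spread is a union of members of the other. Choose a perfectly paired couple, pass to the two annihilators, and repeat. This gives
\[
W=E_1\oplus\dots\oplus E_m,\qquad W^*=E_1^*\oplus\dots\oplus E_m^*,
\]
with $E_i\in\cE$, $E_i^*\in\cE^*$, and $E_i^*\perp E_j$ for $i\neq j$. Here $m=n/d\geq2$. Identify $E_i^*$ with $E_i$ using $|\cdot|_{E_i}$, and let $S_{ij}(q):E_j\to E_i$ be the blocks of $S(q)$.

By Step 1, $S_{ii}(q)=\alpha_i(q)I$ for a nonnegative quadratic form $\alpha_i$. It depends only on $q_i$, by \eqref{eq:kernel}. Applying \eqref{eq:min} to $q\in E_i^*$ gives $\alpha_i=|q_i|^2$. Positivity of $S(q)$ now yields $\|S_{ij}(q)\|\leq|q_i||q_j|$. As $S_{ij}$ is quadratic in $q$, it follows that for $i\neq j$,
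\begin{equation}\label{eq:bilinear}
S_{ij}(q)\text{ depends only on $(q_i,q_j)$, and is bilinear in them.}
\end{equation}

\emph{Step 3: the product.} Let $q_1\neq0$. Since $S(q)$ has rank $d$,
\[
S(q)=|q_1|^2JJ^t,\qquad J=(I,J_2,\dots,J_m):E_1\to W^*,\qquad J_i=S_{i1}(q)/|q_1|^2 .
\]
The image of $J$ is $E^*(q)$. So $J$ depends only on $E^*(q)$, and $q_i=J_iq_1$. The diagonal blocks give $|q_1|^2J_iJ_i^t=|q_i|^2I$.

Fix a unit vector $e\in E_1$. For $i\geq2$ and $a\in E_i$, put $\mu_i(a)=S_{i1}(e+a)$. By \eqref{eq:bilinear} and the preceding paragraph,
\[
\mu_i\text{ is linear},\qquad\mu_i(a)\mu_i(a)^t=|a|^2I,\qquad\mu_i(a)e=a .
\]
For a general $q$ with $q_1\neq0$, the space $E^*(q)$ contains a vector $(e,a_2,\dots,a_m)$. Therefore
\begin{equation}\label{eq:J}
J_i=\mu_i(a_i),\qquad\text{where $a_i$ is determined by }\mu_i(a_i)q_1=q_i .
\end{equation}
Choose a unit vector $e_i\in E_i$, and identify $E_i$ with $E_1$ by the isometry $\mu_i(e_i)$. Then $\mu_i(e)=I$. The product $a\cdot z=\mu_2(a)z$ on $E_1$ has unit $e$ and satisfies $|a\cdot z|=|a||z|$. By Hurwitz's theorem (see \cite{Baez}), this normed algebra is one of $\R,\mathbb C,\mathbb H,\mathbb O$. Call it $\K$.

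\emph{Step 4: associativity.} Suppose that $m\geq3$, and let $i\geq3$. By \eqref{eq:bilinear}, the block
\[
S_{i2}(q)=|q_1|^2\mu_i(a_i)\mu_2(a_2)^t
\]
does not depend on $q_1$. Let $a,z$ be unit vectors. Take $q_2=q_i=z$, and compare $q_1=z$ with $q_1=e$. This gives $I=\mu_i(z)\mu_2(z)^t$, so all the $\mu_i$ equal one map $\mu$. Now take $q_2=a\cdot z$ and $q_i=z$, and make the same comparison. This gives $\mu(a)^t=\mu(z)\mu(a\cdot z)^t$, that is, $\mu(a\cdot z)=\mu(a)\mu(z)$. So $\K$ is associative.

In all cases $R(q,p)=|q_1|^2|J^tp|^2$, and $\mu(a)^t$ is left multiplication by $\bar a$. With \eqref{eq:J}, this is \eqref{eq:normal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:frankel}}

By Corollary \ref{cor:dichotomy}, we may assume that we are in the setting of this section, with $c$ normalized as in Proposition \ref{prop:poly}. Let $\K$ and $m$ be given by Proposition \ref{prop:normal}. The cost $c_\K$ on $\K P^m$ also falls under this section, with the same $n$ and $d$, and it is already normalized. So there are linear identifications of $N^{y_0}$ and $N_{x_0}$ with two charts of the model, under which the polynomials $b$ agree. It remains to extend these identifications.

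Let $\mathcal P$ be the space of polynomials of degree at most two on $W$, and let $\beta_x=e^{2F_{x_0,x}}\in\mathcal P\setminus\{0\}$ for $x\in M$. The map $x\mapsto\beta_x$ is smooth, since elements of $\mathcal P$ are determined by their values at finitely many points of the open set $N_{x_0}\cap N_x$. If $\beta_{x'}$ is proportional to $\beta_x$, then $F_{x,x'}$ is constant on an open set, so $x'=x$. If the derivative of $\beta_x$ in direction $\xi$ is proportional to $\beta_x$, then $\langle P_x(\cdot),\xi\rangle$ is constant on an open set, so $\xi=0$.

Thus $x\mapsto[\beta_x]$ embeds $M$ in the projective space of $\mathcal P$. As $N^{y_0}$ is dense, the image is the closure of $\{[b(q,\cdot)]:q\in W^*\}$. The model has the same image. So the identification of $N^{y_0}$ extends to a diffeomorphism $M\to\K P^m$, and $\beta_x$ is a smooth positive multiple of its counterpart in the model. The mirror argument identifies $\Mb$ with $\K P^m$.

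It follows that $c=c_\K+a(x)+\bar a(y)$ on $M\times N_{x_0}$, where $a$ is smooth on $M$ and $\bar a$ is smooth on $N_{x_0}$. The mirror identity holds on $N^{y_0}\times\Mb$, with a function of $y$ that is smooth on all of $\Mb$. Comparing the two, we see that this function differs from $\bar a$ by a constant on $N_{x_0}$. So $\bar a$ extends smoothly, and the identity holds everywhere by continuity. This proves (ii). The converse is Example \ref{ex:proj}.

Finally, \eqref{eq:b} gives at $(x_0,y_0)$
\[
\mathfrak S(q,p)=\partial_s^2\partial_t^2G(sq,tp)\big|_{s=t=0}=2R(q,p)-4\langle q,p\rangle^2 .
\]
This vanishes for the orthogonal vectors $q\in E_1^*$ and $p\in E_2$. The point $(x_0,y_0)$ was arbitrary, so in case (ii) the strong MTW condition fails everywhere. \qed

\section{Long-time Existence and Regularity}

\subsection{Preliminary Estimates}

\begin{lemma}\label{lem:adm}
Let $u$ be admissible. Then $T_u$ is a diffeomorphism, so $\sigma_u$ is a probability density. The function $\bar u$ defined by $\bar u(T_ux)=-u(x)-c(x,T_ux)$ satisfies
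\begin{equation}\label{eq:dual}
u(x)+\bar u(y)+c(x,y)\geq0,\quad\text{with equality exactly on }L_u .
\end{equation}
Moreover, $c\leq\osc u+C_0$ on $L_u$, where $C_0$ depends only on $c$.
\end{lemma}

\begin{proof}
Since $w>0$, the map $T_u$ is a covering. It is also a homotopy equivalence, being a section of $N\to M$ followed by $N\to\Mb$. So it is a diffeomorphism. For each $y$, the function $u+c(\cdot,y)$ attains a finite minimum by (C1), and its only critical point is $T_u^{-1}(y)$. This gives \eqref{eq:dual}, and also the last assertion with $C_0=\sup_y\min_xc(x,y)$. This constant is finite because $\min_xc(x,\cdot)$ is finite and upper semicontinuous.
\end{proof}

Let $u$ solve \eqref{eq:flow} with admissible initial data $u_0$. Such a solution exists for a short time, since the equation is parabolic. Write $\sigma_t=\sigma_{u(t)}$ and $f=u_t=\log(\sigma_t/\rho)$. With upper indices on $\sA$ and $\Psi$ denoting derivatives in $p$, the linearized operator is
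\[
\cL=w^{ij}(\nabla_{ij}-\sA_{ij}^k\nabla_k)-\Psi^k\nabla_k-\partial_t .
\]
Since $\cL f=0$, the maximum principle gives
\begin{equation}\label{eq:max}
|u_t|\leq C_1,\qquad\osc u(t)\leq\osc u_0+2C_1t .
\end{equation}
By Lemma \ref{lem:adm} and (C1), the flow cannot reach the cut locus in finite time.

\subsection{Slope Estimates for the Graph}

\begin{proposition}\label{prop:C2}
Suppose that $\osc u(t)\leq\Lambda$ on $[0,t_1)$. Then $C^{-1}g\leq w\leq Cg$, and all derivatives of $u$ of positive order are bounded, with constants that do not depend on $t_1$.
\end{proposition}

\begin{proof}
We follow \cite{TW,JTY}. By Lemma \ref{lem:adm}, $\nabla u$ stays in a compact subset of $T^*M$. By \eqref{eq:max}, $\det w$ is bounded above and below. In particular $\cT=\sum w^{ii}$ is bounded below. We compute at a point, in an orthonormal frame that diagonalizes $w$, with $w_{11}\geq1$ the largest eigenvalue.

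Differentiating \eqref{eq:flow} once gives $\cL u_k=O(\cT)$. Hence
\begin{equation}\label{eq:first}
\cL\big(\tfrac12|\nabla u|^2\big)=w^{ij}u_{ki}u_{kj}+O(\cT)\geq w_{11}-C\cT .
\end{equation}
Differentiating twice and commuting derivatives gives
\[
\cL u_{11}=w^{ii}w^{jj}(\nabla_1w_{ij})^2+w^{ii}\sA_{ii}^{kl}u_{k1}u_{l1}+O(w_{11}\cT+w_{11}^2).
\]
We have $u_{k1}=w_{11}\delta_{k1}+O(1)$, and $\sA_{ii}^{11}\geq0$ for $i\neq1$ by the weak MTW condition. So the second term is at least $-Cw_{11}\cT$. Also $\cL[\sA_{11}(x,\nabla u)]=O(\cT+w_{11})$. Therefore
\[
\cL\log w_{11}\geq\frac{w^{ii}w^{jj}(\nabla_1w_{ij})^2}{w_{11}}-\frac{w^{ii}(\nabla_iw_{11})^2}{w_{11}^2}-C(\cT+w_{11}).
\]
For $i>1$ we have $\nabla_iw_{11}=\nabla_1w_{i1}+O(w_{11})$, so $(\nabla_iw_{11})^2\leq2(\nabla_1w_{i1})^2+Cw_{11}^2$. Keeping the terms $(1,1)$, $(i,1)$ and $(1,i)$ of the first sum, we obtain
\begin{equation}\label{eq:second}
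\cL\log w_{11}\geq-C(\cT+w_{11}).
\end{equation}

For the barrier, let $\zeta=u_0-u+\int_Mu\rho$. Both $\zeta$ and $\zeta_t$ are bounded. We have $\nabla^2u_0-\sA(x,\nabla u_0)\geq2\varepsilon g$ for some $\varepsilon>0$. By Taylor's formula and \eqref{eq:mtw},
\[
\sA_{ii}(x,\nabla u_0)-\sA_{ii}(x,\nabla u)-\sA_{ii}^k(x,\nabla u)\zeta_k\geq-C|\zeta_i| .
\]
Hence
\[
\cL\zeta\geq2\varepsilon\cT-Cw^{ii}|\zeta_i|-C\geq\varepsilon\cT-C_2w^{ii}\zeta_i^2-C,
\]
and so, for some $\varepsilon'>0$,
\begin{equation}\label{eq:barrier}
\cL e^{C_2\zeta}\geq\varepsilon'\cT-C .
\end{equation}

Maximize $\log w(e,e)+\frac\kappa2|\nabla u|^2+\kappa'e^{C_2\zeta}$ over unit vectors $e$ and times in $[0,t']$, where $t'<t_1$. If the maximum occurs at a positive time and $w(e,e)\geq1$ there, extend $e$ by radial parallel transport. Then \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:barrier} give
\[
0\geq(\kappa-C)w_{11}+(\varepsilon'\kappa'-C-C\kappa)\cT-C\kappa' .
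\]
Choosing first $\kappa$ and then $\kappa'$ large, we bound $w$ from above. The bound on $\det w$ then bounds $w$ from below. Now \eqref{eq:flow} is uniformly parabolic and concave in $\nabla^2u$. The Evans-Krylov and Schauder estimates \cite{Lieb} give the higher derivatives.
\end{proof}

By \eqref{eq:max} and Proposition \ref{prop:C2}, the flow exists for all time.

\section{Stability and Convergence}

\subsection{Convergence of the Lagrangian Angle}

Differentiating $du+d_xc(x,T_u)=0$ in $t$ gives $\partial_tT_u=DT_u(X)$ with $X^i=w^{ij}f_j$. So $\partial_t\sigma_t$ is the Lie derivative of $\sigma_t$ along $X$. For every smooth convex function $\Phi$ on $(0,\infty)$, integration by parts gives
\begin{equation}\label{eq:mono}
\frac d{dt}\int_M\Phi(\sigma_t/\rho)\,\rho=-\int_M\Phi''(e^f)\,e^fw^{ij}f_if_j\,\sigma_t\leq0 .
\end{equation}
In particular, the entropy $H(\sigma)=\int\sigma\log(\sigma/\rho)$ is nonincreasing along the flow, and the volume is nondecreasing.

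Let $\cJ(u)=\int\bar u\rb$. By \eqref{eq:dual}, $\partial_t\bar u=-f\circ T_u^{-1}$. Therefore
\begin{equation}\label{eq:dJ}
\frac d{dt}\cJ(u)=-\int_Mf\sigma_t=-H(\sigma_t).
\end{equation}

\begin{lemma}\label{lem:limit}
There is a probability density $\sigma_*=e^{f_*}\rho$, with $f_*$ bounded and independent of $u_0$, such that $f\to f_*$ and $(u(t)-u_0)/t\to f_*$ in $L^p$ for all $p<\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of probability densities $\sigma$ on $M$ that admit a coupling with $\rb$ of finite cost. This set is convex and contains every $\sigma_t$. For $\sigma\in\mathcal D$, integrating \eqref{eq:dual} against such a coupling gives $\cJ(u)+\int u\sigma\geq-C_\sigma$. Put
\[
\phi_t=\frac{u(t)-u_0}t=\frac1t\int_0^tf(\cdot,s)\,ds .
\]
Then \eqref{eq:dJ} yields
\[
\frac1t\int_0^tH(\sigma_s)\,ds\leq\int_M\phi_t\sigma+\frac{C'_\sigma}t .
\]
By Jensen's inequality $\int e^{\phi_t}\rho\leq1$. Since $\phi_t\sigma\leq\sigma\log(\sigma/\rho)-\sigma+e^{\phi_t}\rho$, it follows that $\int\phi_t\sigma\leq H(\sigma)$. As $H(\sigma_t)$ is monotone, we conclude that $H(\sigma_t)\to\inf_{\mathcal D}H$.

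We finish as in \cite{Csiszar}. Pinsker's inequality gives
\[
\tfrac12H(\sigma)+\tfrac12H(\sigma')-H\big(\tfrac12(\sigma+\sigma')\big)\geq\tfrac18\|\sigma-\sigma'\|_{L^1}^2 .
\]
So all minimizing sequences for $H$ in $\mathcal D$ converge in $L^1$ to one density $\sigma_*$. Since $|f|\leq C_1$, we get $f\to f_*$ in $L^p$, and the same holds for the averages $\phi_t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:TY}}

We begin with the necessity of stability.

\begin{lemma}\label{lem:nec}
Suppose that $v_j$ are admissible, that the graphs $L_{v_j}$ lie in a fixed compact subset of $N$, and that $\sigma_{v_j}\to\rho$ in $L^1$. Then $(\rho,\rb)$ is stable.
\end{lemma}

\begin{proof}
Let $A,B$ be nonempty closed sets with $A\times B\subset\Cut$. Then $A\neq M$, by (C2). For a small closed neighborhood $A'$ of $A$, the set $A'\times B$ misses every $L_{v_j}$. So $\sigma_{v_j}(A')+\rb(B)\leq1$, and in the limit $\rho(A')+\rb(B)\leq1$. As $M$ is connected, $\rho(A)<\rho(A')$.
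\end{proof}

A special graph $L_v$ has $\sigma_v=\rho$, since both densities have mass one. So the lemma shows that (b) implies (a). It is clear from \eqref{eq:flow} that (d) implies (b).

\emph{(a) implies (c).} There are $\Lambda,\delta>0$ such that
\[
\rho(A)+\rb(B)\leq1-\delta
\]
whenever $A,B$ are nonempty and closed and $c\geq\Lambda$ on $A\times B$. Otherwise a Hausdorff limit of such pairs would violate \eqref{eq:stable}, because $c$ is continuous and measures of closed sets are upper semicontinuous.

By \eqref{eq:dual}, we have $c\geq\Lambda$ on the product of $A_s=\{u\leq s\}$ and $B_s=\{\bar u\leq-s-\Lambda\}$. So $1-\rho(A_s)-\rb(B_s)$ is nonnegative for all $s$, and it is at least $\delta$ for $\min u\leq s\leq-\Lambda-\min\bar u$. The equality case of \eqref{eq:dual} gives $-\min\bar u\geq\max u+\min c$. Therefore
\[
\int_Mu\rho+\cJ(u)+\Lambda=\int_{\R}\big(1-\rho(A_s)-\rb(B_s)\big)\,ds\geq\delta\osc u-C .
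\]
By \eqref{eq:dJ}, the left side has time derivative $-\int(\sigma_t-\rho)\log(\sigma_t/\rho)\leq0$. Hence $\osc u(t)$ is bounded, and (c) follows from Lemma \ref{lem:adm}.

\emph{(c) implies (d).} Now $\nabla u$ is bounded, so $\osc u$ is bounded and Proposition \ref{prop:C2} applies on $[0,\infty)$. The equation $\cL f=0$ is uniformly parabolic with bounded coefficients on a closed manifold. The parabolic Harnack inequality \cite{Lieb} then shows that $\osc f$ decays exponentially. Since $\int e^f\rho=1$, the function $f$ vanishes somewhere at each time. So $u$ converges exponentially in $C^0$, and by interpolation in every $C^j$. The limit $u_\infty$ is admissible, and $\sigma_{u_\infty}=\rho$. By \eqref{eq:dual}, its graph carries the unique optimal coupling of $\rho$ and $\rb$.

Finally, suppose that $\max_{L_{t_j}}c$ is bounded along a sequence $t_j\to\infty$. Then $\osc u(t_j)$ is bounded, so $f_*$ is constant by Lemma \ref{lem:limit}. Hence $\sigma_{t_j}\to\rho$, and the pair is stable by Lemma \ref{lem:nec}. \qed

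\subsection{Proof of Theorem \ref{thm:HN}}

Put $\theta_\infty=-f_*/2$. The convergence in (i) is Lemma \ref{lem:limit}. By \eqref{eq:mono}, the volume increases to $\int e^{-\theta_\infty}\rho$. This number does not depend on $L_0$, so it is the supremum of all the volumes.

For closed $A\subset M$, the set $T_u(A)$ is disjoint from $A^\perp$. Letting $t\to\infty$, we get
\begin{equation}\label{eq:hall}
\sigma_*(A)+\rb(A^\perp)\leq1 .
\end{equation}
We show that equality holds on the sublevel sets of $f_*$.

The functions $\bar\phi_t=-(\bar u(t)-\bar u_0)/t$ are bounded by $C_1$. Let $\bar\phi$ be a weak-$*$ limit of them along a sequence $t\to\infty$. Dividing \eqref{eq:dual} by $t$, and using \eqref{eq:dJ}, we find
\begin{equation}\label{eq:limitdual}
f_*(x)\geq\bar\phi(y)\ \text{ for a.e. }(x,y)\in N,\qquad\int\bar\phi\,\rb=H(\sigma_*)=\int f_*\sigma_* .
\end{equation}
For $s\in\R$, let $A_s$ be the support of $\rho$ restricted to $\{f_*\leq s\}$. Let $B_s$ be the support of $\rb$ restricted to $\{\bar\phi>s\}$. Since $N$ is open, \eqref{eq:limitdual} shows that $B_s\subset A_s^\perp$. Put
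\[
A_s'=\bigcap_{y\in A_s^\perp}\Cut^y ,
\]
where the empty intersection is $M$. The sets $A_s'$ are totally convex and increase with $s$. Also $A_s\subset A_s'$ and $(A_s')^\perp=A_s^\perp$. By \eqref{eq:hall},
\begin{equation}\label{eq:chain}
\sigma_*\{f_*\leq s\}+\rb\{\bar\phi>s\}\leq\sigma_*(A_s')+\rb\big((A_s')^\perp\big)\leq1 .
\end{equation}
Thus $\rb\{\bar\phi>s\}\leq\sigma_*\{f_*>s\}$ for all $s$. The two distributions have the same mean by \eqref{eq:limitdual}, so they are equal. Hence equality holds throughout \eqref{eq:chain}. It follows that $A_s'=\{f_*\leq s\}$ up to a null set, and that $A_s'$ gives equality in \eqref{eq:hall}.

For any closed $A$, \eqref{eq:hall} gives
\begin{equation}\label{eq:energy}
e^s\rho(A)+\rb(A^\perp)\leq1+\int_A(e^s-e^{f_*})\,\rho\leq1+\int_M(e^s-e^{f_*})_+\,\rho .
\end{equation}
Both inequalities are equalities for $A=A_s'$. Equality in the second forces $A\subset\{f_*\leq s\}$ up to a null set. This proves (ii), with $Z_\alpha=A'_{-2\alpha}$.

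If $f_*=0$, then \eqref{eq:hall} is semistability. Conversely, if the pair is semistable, then the left side of \eqref{eq:energy} with $s=0$ is at most $1$ for every closed $A$. Taking $A=A_0'$ gives $f_*\geq0$ almost everywhere. Since $\int e^{f_*}\rho=1$, we get $f_*=0$. This proves (iii). \qed

\begin{remark}
The restriction to graphs loses very little. A closed connected immersed spacelike Lagrangian is a covering of $M$, so by Theorem \ref{thm:frankel} it is a graph unless $M=\R P^n$. A two-sheeted one over $\R P^n$ lifts to a graph for the cost $c_0$ on $S^n$, with even densities. Such densities are stable: if $A\times B\subset\Cut$ with $A,B$ nonempty, then $A$ and $B$ each lie in a closed hemisphere, and they cannot both be hemispheres. So the flow converges in this case as well.
\end{remark}

\end{document}
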